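# Semistable 4-fold flips without resolution of singularities

Claude

*Autonomous unpublished manuscript*

**1 Introduction.** The aim of this note is to construct semistable 4-fold flips in mixed and positive characteristic without assuming resolution of singularities in dimension 4. The usual construction is Corti's reduction to special flips [Co]. It starts from a log resolution of the total space, and so in dimension 4 it has given only conditional results. Here the flip is first built on one component of the closed fibre, where resolution is available, and is then extended to the total space.

Throughout, $\mathcal O$ is an excellent discrete valuation ring whose residue field $k$ is perfect of characteristic $p>5$. Its fraction field may have characteristic $0$ or $p$. The closed and generic fibres of an $\mathcal O$-scheme $X$ are $X_0$ and $X_\eta$. Dimension means absolute dimension, and boundaries have rational coefficients. Singularities of pairs are defined by divisorial valuations, as in [Ko], so a dlt pair is not assumed to have a resolution.

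**1.1 Definition.** A *semistable 4-fold* is a $\mathbb Q$-factorial dlt pair $(X,B)$ of dimension 4, projective and flat over $\mathcal O$, with $\operatorname{Supp}X_0\subset\lfloor B\rfloor$.

A *flipping contraction* is a small contraction $\varphi:X\to Z$ of a $(K_X+B)$-negative extremal ray of $\overline{NE}(X/\mathcal O)$. As in [Co], it is *special* if some component of $X_0$ has nonzero degree on the ray.

For example, a projective strictly semistable family of 3-folds, with $B=X_0$, is a semistable 4-fold. The main results are the following.

**1.2 Theorem.** *Every flipping contraction of a semistable 4-fold has a flip.*

**1.3 Theorem.** *Let $(X,B)$ be a semistable 4-fold. Every $(K_X+B)$-negative extremal ray can be contracted. The minimal model program for $K_X+B$ over $\mathcal O$, with scaling of an ample $\mathbb Q$-divisor, can be run, and it ends with a minimal model or a Mori fibre space.*

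**1.4** Here is what was known. Corti's theorem [Co, 1.3] reduces semistable 3-fold flips in characteristic 0 to special ones. Over a field of characteristic 0, flips now exist in every dimension [BCHM]. In positive residue characteristic, semistable 3-fold flips are due to Kawamata [Ka] for $p\ge5$ and to Takamatsu and Yoshikawa [TY] in general.

In dimension 4, Hacon and Witaszek [HW] constructed special flips when $B$ has standard coefficients. They deduced the semistable program for such $B$, in nonnegative Kodaira dimension, *assuming that all pairs birational to $X$ have log resolutions*. They describe the removal of this assumption as a very difficult problem in general. Under the same assumption, Xie and Xue [XX] proved 1.3 in mixed characteristic, and its pseudo-effective case over curves in characteristic $p$. Waldron's recent cone theorem for 4-folds [Wa2] also assumes resolution. Theorems 1.2 and 1.3 are unconditional.

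Special and nonspecial flips both come from one local statement. It makes no assumption on the discrepancies of the total space.

**1.5 Theorem.** *Let $Z=\operatorname{Spec}R$ be the localization, at a closed point of the closed fibre, of a normal 4-fold flat and of finite type over $\mathcal O$. Let $T\subset Z_0$ be a prime divisor, with normalization $T^\nu$. Let $\Delta\ge0$ be a $\mathbb Q$-divisor not containing $T$, such that $K_Z+T+\Delta$ is $\mathbb Q$-Cartier and $(T^\nu,\operatorname{Diff}\Delta)$ is klt. Let $D$ be a Weil divisor, $\mathbb Q$-Cartier in codimension 2, such that*
$$K_Z+T\sim_{\mathbb Q}aD,\qquad T\sim_{\mathbb Q}bD,\qquad a,b\in\mathbb Q,\quad b\ge0 .$$
*Then $\mathcal A=\bigoplus_{m\ge0}H^0(Z,mD)$ is a finitely generated $R$-algebra.*

The nonspecial flips have $b=0$, while $b>0$ is the case of pl flips.

**1.6 Remark.** One would like 1.2 in all dimensions and residue characteristics, and I do not prove that. The argument uses resolution and the minimal model program on $T$. It also uses 2.1.4 and 2.1.5 below, both of which fail for $p\le5$.

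In §2 I collect the results that are quoted. In §3 I show that restrictions of sections to $T$ are governed asymptotically by the divisors of log discrepancy at most 1. Theorem 1.5 is proved in §4, and Theorems 1.2 and 1.3 in §5.

**1.7 Sources.** The use of the restricted algebra, and of saturation to prove rationality, is due to Shokurov [Sh]. Hacon and McKernan [HM] controlled this algebra by the minimal model program one dimension lower. The iteration in 3.5, where an ample twist is paid for only once, is modelled on the proofs of invariance of plurigenera by Siu [Si] and Păun [Pa]. Lifting Frobenius traces in order to construct flips goes back to Hacon and Xu [HX]. The stabilization of $H^1$ in 4.6 is an argument of Zariski. The gluing and termination arguments of §5 are adapted from [Ke], [Fu], [HW] and [XX].

**2 Threefolds and the Frobenius trace.**

**2.1** The following facts hold for 3-folds over $k$. The birational and local ones hold also for their localizations at finitely many closed points.

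2.1.1 Pairs and ideals have projective log resolutions [CP], [CJS].

2.1.2 The minimal model program holds [HX], [Bi2], [BW], [GNT], [HNT]. I use the following consequences.

(a) A klt pair $(V,\Gamma)$ has a $\mathbb Q$-factorial projective birational model $W\to V$ whose prime divisors are exactly the divisors of log discrepancy $\le1$.

(b) If $V$ is affine, every effective $\mathbb R$-divisor $P$ on this $W$ has an ample model. This is a birational contraction $W\dashrightarrow V^+$ over $V$ such that the image $L$ of $P$ is $\mathbb R$-Cartier and ample, and $H^0(W,\lfloor mP\rfloor)=H^0(V^+,\lfloor mL\rfloor)$ for all $m\geq0$. To obtain it, run the program for $K_W+\Gamma_W+\varepsilon P$, where $\Gamma_W$ is the crepant boundary, and apply the base point free theorem.

(c) If $(V,\Gamma)$ is projective and klt, a nef $\mathbb Q$-Cartier divisor $L$ with $L-K_V-\Gamma$ ample is semiample.

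(d) The cone theorem holds for projective dlt pairs. Over $\bar k$, the negative extremal rays are spanned by curves $C$ with $-(K_V+\Gamma)\cdot C\le6$.

(e) Let $(V,\Gamma+H)$ be projective, $\mathbb Q$-factorial and dlt, with $K_V+\Gamma+H$ nef. Suppose that $H\ge0$ is big and that its augmented base locus contains no log canonical centre. Then every $(K_V+\Gamma)$-program with scaling of $H$ terminates (see [XX, 3.1]).

2.1.3 If $(V,\Gamma)$ is projective and klt (resp. dlt) and $H$ is ample, there is an effective $H'\sim_{\mathbb Q}H$ with $(V,\Gamma+H')$ klt (resp. dlt) [B+, §2].

2.1.4 A klt pair with coefficients of the form $1-1/n$ is strongly $F$-regular at all points of codimension $\le2$ [ST, Theorem 1.2].

2.1.5 Let $(V,\Gamma)$ be klt, and let $M$ be a Weil divisor such that $M+\Gamma'$ is $\mathbb Q$-Cartier for some $0\le\Gamma'\le\Gamma$. Then $\mathcal O_V(M)$ is Cohen–Macaulay [BK, Theorems 3 and 19].

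2.1.6 Let $(V,\Gamma)$ be a pair and $g:V\to V'$ a contraction with $-(K_V+\Gamma)$ $g$-ample. Then the non-klt locus has geometrically connected fibres over $V'$ [NT, Theorem 1.2].

**2.2** From here to the end of §4 the notation is that of 1.5. Write $T^\nu=\operatorname{Spec}R'$, and let $F$ be the function field of $T$. A *model* is a normal scheme $Y$, projective and birational over $T^\nu$. If $h$ is a rational function on $Z$ which is regular at the generic point of $T$, its restriction is denoted $\bar h\in F$.

Choose $K_Z$ so that
$$K:=K_Z+T$$
does not contain $T$. The Poincaré residue then fixes a canonical divisor $K_Y$ on every model. Since $Z$ is local, $r(K+\Delta)=\operatorname{div}\psi$ for some integer $r>0$ and some function $\psi$. On every model put
$$\Lambda=\tfrac1r\operatorname{div}\bar\psi .$$
On $T^\nu$ this equals $K_{T^\nu}+\operatorname{Diff}\Delta$. So a prime divisor $E\subset Y$ has coefficient $a(E)-1$ in $K_Y-\Lambda$, where $a(E)>0$ is its log discrepancy.

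The trace of Frobenius is an additive map $\kappa:F\to F$ with $\kappa(x^py)=x\kappa(y)$. Let $\tau\subset\omega_{R'}\subset F$ be the test module, that is, the smallest nonzero submodule of $\omega_{R'}$ stable under $\kappa$. It commutes with completion, and it lies in the image of the trace from every finite cover (see [BST]). Minimality gives $\kappa(\tau)=\tau$. For $0\neq c\in R'$, the modules $\kappa^e(c\tau)$ increase with $e$, and their union is $\kappa$-stable. Therefore
$$\kappa^e(c\tau)=\tau\qquad\text{for }e\gg0. \tag{2.2.1}$$

On each model, $H$ denotes a fixed ample and globally generated Cartier divisor.

**2.3 Lemma.** *Let $N$ be a $\mathbb Q$-Cartier $\mathbb Q$-divisor on a model $Y$, with $N-3H$ ample. Let $y\in Y$ be a point where $(Y,\lceil N\rceil-N)$ is strongly $F$-regular. For $e\gg0$, the $\mathcal O_{Y,y}$-module generated by $\kappa^e\bigl(\tau\cdot H^0(Y,\lfloor p^eN\rfloor)\bigr)$ contains $\mathcal O_Y(K_Y+\lceil N\rceil)_y$.*

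*Proof.* Put $q=p^e$ and $\Xi=\lceil N\rceil-N$. By Serre vanishing, $H^i(Y,\lfloor q(N-iH)\rfloor)=0$ for $1\le i\le3$ and $e\gg0$. So the $e$-th Frobenius pushforward of $\mathcal O_Y(\lfloor qN\rfloor)$ is $0$-regular with respect to $H$, and hence globally generated. Fix $0\ne c\in\tau$. The module in the statement then contains $\kappa^e\bigl(c\,\mathcal O_Y(\lfloor qN\rfloor)_y\bigr)$.

Take an effective divisor $C\ge K_Y+\operatorname{div}c$. Then
$$c\,\mathcal O_Y(\lfloor qN\rfloor)\supset\mathcal O_Y\bigl(K_Y+q\lceil N\rceil-\lceil q\Xi\rceil-C\bigr).$$
By strong $F$-regularity, the map from $\mathcal O_Y$ to the Frobenius pushforward of $\mathcal O_Y(\lceil q\Xi\rceil+C)$ splits at $y$ for $e\gg0$. Apply $\mathcal Hom(-,\mathcal O_Y(K_Y+\lceil N\rceil))$ to this map. It follows that $\kappa^e$ maps the sheaf on the right onto $\mathcal O_Y(K_Y+\lceil N\rceil)$ at $y$. ∎

The only vanishing theorem used on the 4-fold is contained in the following affine case of [B+, Theorem 7.2]. In mixed characteristic it rests on Bhatt's theorem [Bh]. It needs no resolution.

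**2.4 Theorem.** *Let $\hat Z$ be the completion of $Z$, and $\hat T$ the preimage of $T$. Let $\Phi\ge0$ be a $\mathbb Q$-divisor having no component in common with $\hat T$, with $K_{\hat Z}+\hat T+\Phi$ $\mathbb Q$-Cartier. Then restriction is a surjection*
$$\mathbf B^0_{\hat T}(\hat Z,\hat T+\Phi;\mathcal O_{\hat Z})\longrightarrow\mathbf B^0(\hat T^\nu,\operatorname{Diff}\Phi;\mathcal O_{\hat T^\nu}).$$

All that is needed about the source is that, by its definition, it is an ideal contained in $\mathcal O_{\hat Z}(-\lfloor\Phi\rfloor)$. On each component of $\hat T^\nu$, the target is the intersection, over all normal finite covers $\pi:V\to\hat T^\nu$, of the traces of
$$H^0\bigl(V,K_V+\lceil-\pi^*(K_{\hat T^\nu}+\operatorname{Diff}\Phi)\rceil\bigr).$$

**3 Restricted sections.**

In this section $G$ and $G'$ are Weil divisors on $Z$ not containing $T$.

**3.1 Definition.** Let $V(G)\subset F$ be the image of $H^0(Z,G)$. It is a nonzero fractional ideal of $\mathcal O_T$. Put
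$$V^*(G)=\{y\in F:\ \text{for some }c\ne0,\ \ cy^l\in V(lG)\ \text{for all }l\ge1\}.$$

These sets have the following properties.

3.1.1 $V^*(G)$ is a fractional ideal of $R'$ which contains $V(G)$ and increases with $G$. Moreover $V^*(G)V^*(G')\subset V^*(G+G')$, and $V^*(G+\operatorname{div}h)=\bar h^{-1}V^*(G)$ when $h$ is a unit along $T$.

3.1.2 If $y^m\in V^*(mG)$ for some $m\ge1$, then $y\in V^*(G)$.

3.1.3 On any model $Y$, every global section of $V^*(G)\mathcal O_Y$ lies in $V^*(G)$.

Indeed, $c$ may always be taken in the conductor of $R'$. The product of the constants of finitely many elements then serves for the whole $R'$-module that they generate. Also $V(-G)V^*(G)\subset V^*(0)=R'$. This gives 3.1.1, and shows that a single $c$ satisfies $cV^*(G)^l\subset V(lG)$ for all $l$. For 3.1.2, multiply the constant by some $c'\ne0$ with $c'y^i\in V(iG)$ for $0\le i<m$. In 3.1.3, a section $y$ is integral over $V^*(G)$, so there is $c'\neq0$ with $c'y^l\in V^*(G)^l$ for all $l$.

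Now define
$$I(G)=\sum_{e\ge0}\kappa^e\bigl(\tau\cdot V^*(p^e(G-K))\bigr).$$
By 3.1.1,
$$V^*(G')\,I(G)\subset I(G+G'). \tag{3.1.4}$$

**3.2 Lemma.** $I(G)\subset V(G)$.

*Proof.* Put $q=p^e$. First let $y=\bar h\ne0$ with $h\in H^0(Z,q(G-K))$. Choose $g\in H^0(Z,-G)$ with $\bar g\ne0$, and set
$$\Phi=\tfrac1q\bigl(\operatorname{div}h+q(G-K)\bigr)+(\operatorname{div}g-G).$$
Both terms are effective and do not contain $T$, and $K+\Phi=\frac1q\operatorname{div}(hg^q)$. Apply 2.4 to the pullback of $\Phi$.

Since $\lfloor\Phi\rfloor\ge\operatorname{div}g-G$, the source is contained in $gH^0(Z,G)\otimes\hat R$. To compute the target, note that
$$K_{T^\nu}+\operatorname{Diff}\Phi=\tfrac1q\operatorname{div}(y\bar g^q),$$
and that it suffices to use covers which factor through the $e$-th Frobenius. The trace from any finite cover contains $\tau$, so the target contains $\bar g\,\kappa^e(y\tau)$. By faithful flatness, $\kappa^e(y\tau)\subset V(G)$.

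Now let $y\in V^*(q(G-K))$, with constant $c\in R'$. By (2.2.1), for $e'\gg0$,
$$\kappa^e(y\tau)=\kappa^{e+e'}\bigl(cy^{p^{e'}}\tau\bigr).$$
The first case applies to $cy^{p^{e'}}$. ∎

**3.3 Corollary.** *If $c\neq0$ and $cy^l\in V^*(lG)$ for all $l\ge1$, then $y\in V^*(G)$.*

*Proof.* We may assume that $c\in R'$. Fix $e$ with $\kappa^e(c\tau)=\tau$. By 3.2,
$$y^l\tau=\kappa^e(cy^{p^el}\tau)\subset V(lG+K).$$
Multiply by a nonzero element of $V(-K)$. ∎

**3.4** For a $\mathbb Q$-Cartier $\mathbb Q$-divisor $N$ on a model $Y$, write $N\preceq G$ if
$$H^0(Y,\lfloor mN\rfloor)\subset V^*(mG)\qquad\text{for all }m\ge1 .$$
By 3.1.2 it is enough to test sufficiently divisible $m$. The relation is preserved when $N$ is decreased. It has three further properties.

3.4.1 If $N$ is Cartier and $\mathcal O_Y(N)\subset V^*(G)\mathcal O_Y$, then $N\preceq G$. This follows from 3.1.3.

3.4.2 If $N\preceq G$, then $N-\Lambda\preceq G-K$. Indeed, for divisible $m$,
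$$H^0(Y,m(N-\Lambda))\subset\bar\psi^{m/r}V^*(mG)=V^*(m(G-K-\Delta))\subset V^*(m(G-K)).$$

3.4.3 If $N\preceq G-K$ and $N-3H$ is ample, then
$$\mathcal O_Y(K_Y+\lceil N\rceil)\subset I(G)\mathcal O_Y\subset V(G)\mathcal O_Y$$
at every point where $(Y,\lceil N\rceil-N)$ is strongly $F$-regular. This is 2.3 together with 3.2. In particular, it holds at every point of codimension 1.

The next proposition is the main step.

**3.5 Proposition.** *Let $0\ne y\in F$. Suppose that $\operatorname{ord}_Ey\ge\operatorname{ord}_EV^*(G)$ for every prime divisor $E$, on any model, with $a(E)\le1$. Then $y\in V^*(G)$.*

*Proof.* Let $Y$ be a log resolution of $(T^\nu,\operatorname{Diff}\Delta)$ on which $V^*(G)\mathcal O_Y=\mathcal O_Y(M)$ is invertible. Then $M$ is nef. Put
$$Q=-\operatorname{div}y,\qquad J=\lceil K_Y-\Lambda\rceil .$$
The divisor $J$ is effective, and its components are exactly the $E\subset Y$ with $a(E)>1$. Along every other prime divisor, $Q\le M$ by hypothesis. Hence
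$$Q\le M+sJ\qquad\text{for some integer }s\ge1 .$$

Choose an effective divisor $A$ on $Y$ such that $A+jJ-3H$ is ample for $0\le j\le s$. Choose $u\in R$ with $\bar u\neq0$ and $A\le\operatorname{div}\bar u$. Now fix $l\ge1$, and put
$$G_l=lG+\operatorname{div}u,\qquad N_{i,j}=A+(l-i)M+iQ+jJ\qquad(0\le i\le l,\ 0\le j\le s).$$
I claim that $N_{i,j}\preceq G_l$ for all $i,j$. For $N_{0,0}$ this follows from 3.4.1.

Suppose that $N_{i,j}\preceq G_l$ with $j<s$, and put $N=N_{i,j}-\Lambda$. Then $N\preceq G_l-K$ by 3.4.2. The divisor $N-3H$ is ample, because $M$ is nef and $Q$ and $\Lambda$ are numerically trivial. The fractional part of $N$ has simple normal crossing support, so $(Y,\lceil N\rceil-N)$ is strongly $F$-regular everywhere. Finally,
$$K_Y+\lceil N\rceil=N_{i,j}+J=N_{i,j+1}.$$
By 3.4.3 and 3.4.1, $N_{i,j+1}\preceq G_l$. Since $N_{i+1,0}\le N_{i,s}$, the claim follows by induction.

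In particular $A+lQ\preceq G_l$. The function $y^l$ is a section of $A+lQ$, so $\bar uy^l\in V^*(lG)$. The element $u$ does not depend on $l$, and 3.3 applies. ∎

**4 Proof of 1.5.**

We may assume that $D$ is not $\mathbb Q$-Cartier. We may replace $D$ by a linearly equivalent divisor or by a positive multiple. So assume that $D$ is effective, does not contain $T$, and is Cartier in codimension 2. The proof has three steps.

**A** We construct a model $T^+$ with an ample $\mathbb Q$-divisor $L$ whose section ring is $\bigoplus V^*(mD)$.

**B** We show that $T^+$ has a natural klt boundary with standard coefficients. As a consequence, sections coming from $Z$ generate away from finitely many points of $T^+$.

**C** We show that, in large degree, all sections on $T^+$ come from $Z$.

**A** Let $W\to T^\nu$ be the model of 2.1.2(a). Define an $\mathbb R$-divisor on $W$ by
$$P=\sum p_EE,\qquad p_E=\sup_m\Bigl(-\frac1m\operatorname{ord}_EV^*(mD)\Bigr).$$
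By 3.1.1 the supremum is a limit. Fix $0\ne g\in V(-D)$. Since $1\in V^*(mD)\subset g^{-m}R'$, we have $0\le P\le\operatorname{div}g$.

**4.1 Lemma.** $V^*(mD)=H^0(W,\lfloor mP\rfloor)$ *for all $m\ge0$.*

*Proof.* The inclusion $\subset$ and the case $m=0$ are clear. Let $y\ne0$ be a section of $\lfloor mP\rfloor$, and fix $l\ge1$. For $n\gg0$, the function $(gy^l)^n$ satisfies the hypothesis of 3.5 for $G=nlmD$.

To see this, consider first the finitely many $E$ with $\operatorname{ord}_Eg>0$. Along them its order is at least $n(1-lmp_E)$, while $\operatorname{ord}_EV^*(nlmD)=-nlmp_E+o(n)$. Along every other $E\subset W$ its order is nonnegative, while $\operatorname{ord}_EV^*(nlmD)=0$.

By 3.5 and 3.1.2, $gy^l\in V^*(lmD)$. Now apply 3.3. ∎

Let $(T^+,L)$ be the ample model of $P$ given by 2.1.2(b). Then
$$V^*(mD)=H^0(T^+,\lfloor mL\rfloor).$$
Every prime divisor of $T^+$ is a divisor of $W$. Hence $\Lambda=K_{T^+}+\Delta^+$ with $\Delta^+\ge0$, and $(T^+,\Delta^+)$ is klt.

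**4.2 Lemma.** *$L$ is a $\mathbb Q$-divisor.*

*Proof.* Let $j$ be any integer with $jL-3H$ ample. The $\mathbb R$-Cartier divisors supported on $\operatorname{div}g$ form a rationally defined vector space which contains $L$. Approximating in this space, and subtracting a small multiple of $\operatorname{div}g$, we find a $\mathbb Q$-Cartier $\mathbb Q$-divisor $L'\le L$ such that $jL'-3H$ is ample and
$$\lceil jL'-\Delta^+\rceil=\lceil jL-\Delta^+\rceil .$$
We have $jL'\preceq jD$. Apply 3.4.2 and 3.4.3 to $N=jL'-\Lambda$ at the points of codimension 1. Since $V(jD)\subset H^0(T^+,\lfloor jL\rfloor)$, we get
$$\lceil jL-\Delta^+\rceil\le\lfloor jL\rfloor .$$
In other words, the fractional part satisfies $\{jL\}\le\Delta^+$ for all $j\gg0$. The coefficients of $\Delta^+$ are less than 1, and the multiples of an irrational number are dense modulo 1. So all coefficients of $L$ are rational. ∎

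**B** Let $\mathcal G$ be the group of Weil divisors $G$ on $Z$, not containing $T$, such that $nG=mD+\operatorname{div}h$ for some integers $n>0$ and $m$. Put
$$d(G)=\frac mn,\qquad L_G=\frac1n(mL+\operatorname{div}\bar h).$$
Both are well defined and additive in $G$, because $D$ is not $\mathbb Q$-Cartier. The divisor $L_G$ on $T^+$ is $\mathbb Q$-linearly equivalent to $d(G)L$. If $d(G)\ge0$, then 3.1.1 and 3.1.2 give
$$V^*(G)=H^0(T^+,\lfloor L_G\rfloor),\qquad L_G\preceq G .$$
By hypothesis $K\in\mathcal G$. Define $\Theta$ by
$$K_{T^+}+\Theta=L_K .$$

**4.3 Lemma.** *The pair $(T^+,\Theta)$ is klt, and its coefficients have the form $1-1/n$. For every $G\in\mathcal G$,*
$$\{L_G\}\le\Theta\qquad\text{and}\qquad\lceil L_G-\Theta\rceil=\lfloor L_G\rfloor .$$

*Proof.* The divisor $r\Delta=\operatorname{div}\psi-rK$ lies in $\mathcal G$, and $L_{r\Delta}=r(\Delta^+-\Theta)$. For large divisible $m$, the divisor $mL$ is Cartier and globally generated, and $V^*(mD)\subset V^*(mD+r\Delta)$. Hence $L_{r\Delta}\ge0$, that is, $\Theta\le\Delta^+$.

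For $d(G)\gg0$, apply 3.4.3 to $N=L_{G-K}$ in codimension 1. This gives $\lceil L_G-\Theta\rceil\le\lfloor L_G\rfloor$, that is, $\{L_G\}\le\Theta$. Adding a divisible multiple of $D$ to $G$ does not change $\{L_G\}$, so the inequality holds for all $G\in\mathcal G$. In particular $0\le\Theta\le\Delta^+$, and $(T^+,\Theta)$ is klt.

Fix a prime divisor $E\subset T^+$, and let $\theta<1$ be its coefficient in $\Theta$. The coefficients of $E$ in the divisors $L_G$ form a subgroup of $\mathbb Q$. It contains $\mathbb Z$ (take $G$ principal) and $\theta$ (take $G=K$). All its fractional parts are at most $\theta$. So it is not dense, and it equals $\frac1n\mathbb Z$ for some $n$. Then $\theta=1-1/n$, and the last assertion follows. ∎

Let $U\subset T^+$ be the open set where $(T^+,\Theta)$ is strongly $F$-regular. By 2.1.4, its complement is a finite set of points of codimension 3.

**4.4 Corollary.** *Let $G\in\mathcal G$.*

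4.4.1 *If $d(G)\gg0$, then $I(G)$ generates $\mathcal O_{T^+}(\lfloor L_G\rfloor)$ on $U$.*

4.4.2 $H^i(U,\lfloor L_G\rfloor)=H^i(T^+,\lfloor L_G\rfloor)$ *for $i=0,1$.*

*Proof.* For $N=L_{G-K}$, Lemma 4.3 gives
$$K_{T^+}+\lceil N\rceil=\lfloor L_G\rfloor,\qquad\lceil N\rceil-N=\Theta-\{L_G\}\le\Theta .$$
So 3.4.3 applies at every point of $U$, which proves 4.4.1. By 2.1.5 with $\Gamma'=\{L_G\}$, the sheaf $\mathcal O_{T^+}(\lfloor L_G\rfloor)$ has depth 3 at the points outside $U$. This proves 4.4.2. ∎

**C** Replace $D$ by a large divisible multiple. Then $L$ is Cartier, and there are $f_1,\dots,f_s\in H^0(Z,D)$, with $\bar f_i\ne0$, such that the open sets where the $\bar f_i$ generate $\mathcal O_{T^+}(L)$ have union exactly $U$. To find them, multiply the generators given by 4.4.1 by sections which cut out $T^+\setminus U$, and use (3.1.4) and 3.2.

Let $f$ be a product of $n\geq1$ of the $f_i$, and let $U_f\subset U$ be the affine open set where $\bar f$ generates $\mathcal O_{T^+}(nL)$. For $G\in\mathcal G+\mathbb ZT$, put
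$$\Gamma_f(G)=\bigcup_{m\ge0}f^{-m}H^0(Z,G+mnD).$$
These modules form a Čech complex $C(G)$.

For $G\in\mathcal G$, restriction to $T$ gives an exact sequence
$$0\to\Gamma_f(G-T)\to\Gamma_f(G)\to H^0(U_f,\lfloor L_G\rfloor)\to0 .$$
Only surjectivity needs proof. The image contains $\bigcup_m\bar f^{-m}I(G+mnD)$. By (3.1.4), this is a module over
$$H^0(U_f,\mathcal O_{T^+})=\bigcup_m\bar f^{-m}V^*(mnD),$$
and by 4.4.1 it generates the sheaf. So it is the whole module of sections on $U_f$.

Let $\varpi$ be a function vanishing to order 1 along $T$. Then $T'=T-\operatorname{div}\varpi$ lies in $\mathcal G$, and multiplication by $\varpi^j$ identifies $C(G+jT)$ with $C(G+jT')$. Extend the notation $L_G$ additively by putting $L_T=L_{T'}$. For $G\in\mathcal G+\mathbb ZT$, define
$$H^i(G,n)=H^i\bigl(C(G)/C(G-nT)\bigr).$$
The exact sequence above and 4.4.2 give
$$H^i(G,1)=H^i(T^+,\lfloor L_G\rfloor)\qquad(i=0,1).$$

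The next lemma measures the failure of a class in $H^0(G,n)$ to come from $Z$.

**4.5 Lemma.** *There is a closed set $\Sigma\subset Z$ of codimension $\ge3$, and there are maps*
$$\delta:H^0(G,n)\longrightarrow H^2_\Sigma\bigl(Z,\mathcal O_Z(G-nT)\bigr),$$
*compatible with enlarging $G$ and $G-nT$ by multiples of $T$. The kernel of $\delta$ is the image of $H^0(Z,G)$, and the target is a finitely generated $R$-module.*

*Proof.* Let $Z_i\subset Z$ be the open set where $f_i$ generates $\mathcal O_Z(D)$, and put $\Sigma=T\setminus\bigcup Z_i$.

Let $x$ be a point of codimension 1 in $T$. Since $D$ is Cartier at $x$, some $h\in H^0(Z,D)$ generates $\mathcal O_Z(D)$ there. Write $f_i=u_ih$ with $u_i\in\mathcal O_{Z,x}$. A point $x'\in T^+$ over $x$ has codimension 1, so some $\bar f_i$ generates $\mathcal O_{T^+}(L)$ at $x'$. As $\bar h$ is also a section of $L$, the corresponding $u_i$ is a unit. Thus $x\notin\Sigma$, and $\Sigma$ has codimension $\geq3$ in $Z$.

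A class in $H^0(G,n)$ is represented by functions $h_i\in\Gamma_{f_i}(G)$, which are sections of $\mathcal O_Z(G)$ on the $Z_i$. They glue to a section of $\mathcal O_Z(G)/\mathcal O_Z(G-nT)$ on $Z\setminus\Sigma$. This section determines the class, as one sees at the generic point of $T$. Define $\delta$ by taking its coboundary in
$$H^1(Z\setminus\Sigma,\mathcal O_Z(G-nT))=H^2_\Sigma(Z,\mathcal O_Z(G-nT)).$$
The kernel is as stated because $H^0(Z\setminus\Sigma,G)=H^0(Z,G)$.

For finite generation we use Grothendieck's finiteness theorem [SGA2, VIII]. It says that $H^2_\Sigma(M)$ is finitely generated, for a finite module $M$, provided that
$$\operatorname{depth}M_x+\operatorname{codim}\bigl(\Sigma\cap\overline{\{x\}},\overline{\{x\}}\bigr)\ge3\qquad\text{for all }x\notin\Sigma .$$
Here $M$ is reflexive. If $x$ has codimension $c$, the two terms are at least $\min(2,c)$ and $\max(1,3-c)$, so the condition holds. ∎

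**4.6** We finish the proof in two cases.

**4.6.1** *The case $b=0$.* Write $n_0T=\operatorname{div}w$, with $w$ in the maximal ideal of $R$. Up to isomorphism, the sheaves $\mathcal O_{T^+}(\lfloor jL_T\rfloor)$ are periodic in $j$. By Serre vanishing, for $m\gg0$,
$$H^1(T^+,\lfloor L_{mD-jT}\rfloor)=0\qquad\text{for all }j .$$
Fix such an $m$, and let $G=mD-iT$. All the maps $H^0(G,n+1)\to H^0(G,n)$ are then surjective.

Let $x\in H^0(G,1)$. For every $j$ it lifts to $H^0(G,1+jn_0)$, so
$$\delta(x)\in w^jH^2_\Sigma(Z,\mathcal O_Z(G-T)).$$
By 4.5 and Krull's intersection theorem, $\delta(x)=0$. Therefore
$$H^0(Z,mD-iT)\big/H^0(Z,mD-(i+1)T)=H^0(T^+,mL+\lfloor-iL_T\rfloor)\qquad(m\gg0).$$

Filter $\mathcal A/w\mathcal A$ by the order of vanishing along $T$. There are $n_0$ quotients. In large degree, the first agrees with the section ring of the ample divisor $L$, and the others agree with finite modules over that ring. Each graded piece is a finite $R$-module. So $\mathcal A/w\mathcal A$ is Noetherian, and hence a finitely generated $R$-algebra. By Nakayama's lemma in each degree, lifts of its homogeneous generators generate $\mathcal A$.

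**4.6.2** *The case $b>0$.* Now $L_T$ is ample. Put $H^i_n=H^i(nT,n)$. There are exact sequences
$$0\to H^0_{n-1}\to H^0_n\to H^0(T^+,\lfloor nL_T\rfloor)\to H^1_{n-1}\to H^1_n\to H^1(T^+,\lfloor nL_T\rfloor).$$
By induction, each $H^1_n$ is a finite $R$-module. The last term vanishes for $n\gg0$. So the maps $H^1_{n-1}\to H^1_n$ are eventually surjective, and hence eventually bijective. Thus $H^0_n\to H^0(T^+,\lfloor nL_T\rfloor)$ is surjective for $n\gg0$.

The modules $\delta(H^0_n)$ form an increasing chain in the finite module $H^2_\Sigma(Z,\mathcal O_Z)$, so the chain is eventually constant. By 4.5, for $n\gg0$, the module $H^0_n$ is the sum of $H^0_{n-1}$ and the image of $H^0(Z,nT)$. Hence
$$H^0(Z,nT)\big/H^0(Z,(n-1)T)=H^0(T^+,\lfloor nL_T\rfloor)\qquad(n\gg0).$$
So the quotient of $\bigoplus_nH^0(Z,nT)$ by the element $1$ of degree one is finitely generated. The algebra itself is then finitely generated. It has a Veronese subalgebra in common with $\mathcal A$, and this completes the proof of 1.5. ∎

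**4.7 Remark.** In both cases, the birational transform of $T$ on $\operatorname{Proj}\mathcal A$ is $T^+$. In particular, it is normal and Cohen–Macaulay.

**5 The semistable program.**

In this section $(X,B)$ is a semistable 4-fold, and $S_1,\dots,S_n$ are the components of $X_0$. By [HW, Lemmas 2.1 and 2.2], which do not use resolution, each normalization $S_i^\nu\to S_i$ is a universal homeomorphism, and dlt adjunction holds on $S_i^\nu$. In characteristic $p$, a section of a pulled back line bundle descends along a finite universal homeomorphism after it is raised to a suitable $p$-power [Ke, §1].

**5.1** One consequence replaces the Bertini theorem on $X$. Let $H$ be an ample $\mathbb Q$-divisor on $X$, and let $S$ be one of the $S_i$. Every effective $\mathbb Q$-divisor on $S^\nu$ which is $\mathbb Q$-linearly equivalent to $H|_{S^\nu}$ is the restriction of an effective $H'\sim_{\mathbb Q}H$. Indeed, a power of its equation descends to $S$, and a further power extends to $X$ by Serre vanishing. We apply this to the divisors given by 2.1.3.

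**5.2 Lemma.** *A nef $\mathbb Q$-divisor $L$ on $X$, with $L-(K_X+B)$ ample, is semiample.*

*Proof.* A line bundle on a projective $\mathcal O$-scheme is semiample if it is so on both fibres. This is [CT, Theorem 1.1] in equal characteristic and [Wi, Theorem 1.2] in mixed characteristic.

On $X_\eta$, apply the base point free theorem to the klt 3-fold $(X_\eta,(1-\varepsilon)B_\eta)$. Over an imperfect field of characteristic $p>5$, this is [Wa1, Theorem 1.1].

On $X_0$ we may pass to the reduced structure. We show by induction that $L$ is semiample on $Y_i=S_1\cup\dots\cup S_i$. Adjunction for $(1-\varepsilon)B+\varepsilon S_i$ gives a klt pair on $S_i^\nu$. So $L|_{S_i^\nu}$ is semiample by 2.1.2(c). Let $g:S_i^\nu\to V$ be its contraction.

Adjunction for $(1-\varepsilon)B+\varepsilon(S_1+\dots+S_i)$ gives a pair on $S_i^\nu$ whose non-klt locus is the preimage $N$ of $Y_{i-1}$. Its log canonical divisor is $g$-antiample. By 2.1.6, $N\to g(N)$ has geometrically connected fibres.

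Take a section of a multiple of $L$ on $Y_{i-1}$. A power of its restriction to $N$ descends to $g(N)$, and a further power extends to $V$. After one more $p$-power, the two sections glue to a section on $Y_i$. The sections so obtained have no common zero on $Y_{i-1}$ or over $g(N)$. The remaining points are dealt with by sections on $V$ which vanish on $g(N)$, extended by zero to $Y_{i-1}$. ∎

**5.3** The cone $\overline{NE}(X/\mathcal O)$ is the sum of the images of the cones $\overline{NE}(S_i^\nu)$. By 2.1.2(d), it is generated by its $(K_X+B)$-nonnegative part together with classes of curves $C$ in the geometric closed fibre satisfying
$$0<-(K_X+B)\cdot C\le6 .$$
The usual consequences are formal. The negative extremal rays are locally finite. Each has a nef supporting $\mathbb Q$-divisor $L$ with $L-(K_X+B)$ ample. The nef thresholds in a program with scaling are rational and are attained on extremal rays (see [Bi1, 3.1]).

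By 5.2, such an $L$ defines the contraction $\varphi:X\to Z$ of its ray. If a $\mathbb Q$-divisor $M$ has degree zero on the ray, then $M+mL$ is another such supporting divisor for $m\gg0$. By 5.2 again:

5.3.1 *Every $\mathbb Q$-divisor of degree zero on the ray is $\mathbb Q$-linearly equivalent to a pullback from $Z$.*

*Proof of 1.2.* Let $\varphi:X\to Z$ be a flipping contraction. Put $D=\varphi_*(m(K_X+B))$, where $m(K_X+B)$ is Cartier. We must show that $\bigoplus_j\mathcal O_Z(jD)$ is finitely generated. A flip over the local scheme of a point spreads out to a neighbourhood. So it is enough to work at a closed point $z\in Z_0$ over which $\varphi$ contracts a curve $C$.

Since $X_0\cdot C=0$, some component $S$ of $X_0$ meets $C$ and has $S\cdot C\le0$. Put $T=\varphi(S)$, so that $z\in T$. Put $B'=(1-\varepsilon)(B-S)$, with $\varepsilon>0$ small. Then $(S^\nu,\operatorname{Diff}B')$ is klt, and $-(K_X+S+B')+\varphi^*A$ is ample for a sufficiently ample $A$ on $Z$.

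By 5.1, this ample class has an effective member $H$ with $(S^\nu,\operatorname{Diff}(B'+H))$ klt. Put $\Delta=\varphi_*(B'+H)$. Then $K_Z+T+\Delta$ is $\mathbb Q$-Cartier, and its pullback is $K_X+S+B'+H$. So $(T^\nu,\operatorname{Diff}\Delta)$ is klt.

By 5.3.1, near $z$ we have
$$K_Z+T\sim_{\mathbb Q}aD,\qquad T\sim_{\mathbb Q}bD,\qquad b=\frac{S\cdot C}{m(K_X+B)\cdot C}\ge0 .$$
Finally, $\varphi$ is small, so it is an isomorphism over the points of codimension $\le2$ of $Z$, and $D$ is Cartier at those points. All the hypotheses of 1.5 hold. ∎

*Proof of 1.3.* Contractions exist by 5.3 and flips exist by 1.2. By 5.3.1 and the negativity lemma, each birational step produces another semistable 4-fold. It remains to prove termination. This is special termination with scaling, as in [XX, §3]. That paper assumes resolution throughout, so I explain why none is needed on $X$.

Suppose that $X=X^0\dashrightarrow X^1\dashrightarrow\cdots$ is an infinite program with scaling of an ample divisor $H$, with scaling numbers $1\ge\lambda_0\ge\lambda_1\ge\cdots$. All but finitely many steps are flips, and each flip has a flipping curve in the closed fibre. So there is a component $S$ of $X_0$ whose transforms contain flipping curves infinitely often. Let $S^i$ be the normalization of its transform on $X^i$, let $B_i$ be the different, and let $H_i$ be the restriction to $S^i$ of the transform of $H$.

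The reduction step of special termination ([Fu, §4.2], [XX, §3]) uses adjunction, the negativity lemma, and the difficulty of the log canonical centres contained in $S$. The negativity lemma can be applied on normalized graphs, and these centres are varieties of dimension $\le3$ over $k$. The conclusion is that, for $i\gg0$, both sides of each flip restrict to small morphisms on $S^i$ and $S^{i+1}$, and the different is preserved. Moreover, the sequence lifts to an infinite $(K_{S^i}+B_i)$-program with scaling of $H_i$ on a small $\mathbb Q$-factorialization of $S^i$. We check that this contradicts 2.1.2(e).

The map $X\dashrightarrow X^i$ is an isomorphism at the generic points of the log canonical centres of $X^i$. So $H_i$ is big, and its augmented base locus contains no log canonical centre of $(S^i,B_i)$. By 5.1, we may choose $H$ in its class so that $(S^0,B_0+H_0)$ is dlt. The first $i$ steps are nonpositive for $K_X+B+\lambda_{i-1}H$, so $(S^i,B_i+\lambda_{i-1}H_i)$ is log canonical.

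Suppose that $\lambda_i<\lambda_{i-1}$ for some large $i$. Then $(S^i,B_i+\lambda_iH_i)$ is dlt, with the same log canonical centres as $(S^i,B_i)$. So 2.1.2(e) applies, a contradiction.

Otherwise $\lambda_i=\lambda>0$ for all large $i$. Replace $B$ by
$$(1-\varepsilon)B+\varepsilon S+H',\qquad H'\sim_{\mathbb Q}\tfrac\lambda2H+\varepsilon(B-S),$$
where $\varepsilon$ is so small that $H'$ is ample. By 5.1, we may choose $H'$ and $H$ so that the new different on $S^0$, plus $H_0$, is a klt boundary. The same sequence is a program for the new boundary, with scaling numbers $\lambda_i-\lambda/2$. The corresponding pairs on the $S^i$ are now klt, and 2.1.2(e) again gives a contradiction. ∎

**References**

[B+] B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *Globally +-regular varieties and the minimal model program for threefolds in mixed characteristic*, arXiv:2012.15801.

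[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[Bh] B. Bhatt, *Cohen–Macaulayness of absolute integral closures*, arXiv:2008.08070.

[Bi1] C. Birkar, *On existence of log minimal models*, Compos. Math. 146 (2010).

[Bi2] C. Birkar, *Existence of flips and minimal models for 3-folds in char p*, arXiv:1311.3098.

[BK] F. Bernasconi, J. Kollár, *Vanishing theorems for threefolds in characteristic p > 5*, arXiv:2012.08343.

[BST] M. Blickle, K. Schwede, K. Tucker, *F-singularities via alterations*, Amer. J. Math. 137 (2015).

[BW] C. Birkar, J. Waldron, *Existence of Mori fibre spaces for 3-folds in char p*, arXiv:1410.4511.

[CJS] V. Cossart, U. Jannsen, S. Saito, *Desingularization: invariants and strategy*, Lecture Notes in Math. 2270 (2020).

[Co] A. Corti, *Semistable 3-fold flips*, arXiv:alg-geom/9505035.

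[CP] V. Cossart, O. Piltant, *Resolution of singularities of threefolds in positive characteristic I, II*, J. Algebra 320 (2008), 321 (2009).

[CT] P. Cascini, H. Tanaka, *Relative semi-ampleness in positive characteristic*, Proc. London Math. Soc. 121 (2020).

[Fu] O. Fujino, *Special termination and reduction to pl flips*, in Flips for 3-folds and 4-folds, Oxford Univ. Press (2007).

[GNT] Y. Gongyo, Y. Nakamura, H. Tanaka, *Rational points on log Fano threefolds over a finite field*, arXiv:1512.05003.

[HM] C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type II*, J. Amer. Math. Soc. 23 (2010).

[HNT] K. Hashizume, Y. Nakamura, H. Tanaka, *Minimal model program for log canonical threefolds in positive characteristic*, arXiv:1711.10706.

[HW] C. Hacon, J. Witaszek, *On the relative minimal model program for fourfolds in positive and mixed characteristic*, arXiv:2009.02631.

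[HX] C. Hacon, C. Xu, *On the three dimensional minimal model program in positive characteristic*, J. Amer. Math. Soc. 28 (2015).

[Ka] Y. Kawamata, *Semistable minimal models of threefolds in positive or mixed characteristic*, arXiv:alg-geom/9303001.

[Ke] S. Keel, *Basepoint freeness for nef and big line bundles in positive characteristic*, Ann. of Math. 149 (1999).

[Ko] J. Kollár, *Singularities of the minimal model program*, Cambridge Univ. Press (2013).

[NT] Y. Nakamura, H. Tanaka, *A Witt Nadel vanishing theorem for threefolds*, arXiv:1712.07358.

[Pa] M. Păun, *Siu's invariance of plurigenera: a one-tower proof*, J. Differential Geom. 76 (2007).

[SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland (1968).

[Sh] V. V. Shokurov, *Prelimiting flips*, Proc. Steklov Inst. Math. 240 (2003).

[Si] Y.-T. Siu, *Invariance of plurigenera*, Invent. Math. 134 (1998).

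[ST] K. Sato, S. Takagi, *General hyperplane sections of threefolds in positive characteristic*, arXiv:1703.00770.

[TY] T. Takamatsu, S. Yoshikawa, *Minimal model program for semi-stable threefolds in mixed characteristic*, arXiv:2012.07324.

[Wa1] J. Waldron, *Mori fibre spaces for 3-folds over imperfect fields*, arXiv:2303.00615.

[Wa2] J. Waldron, *The cone theorem for effective fourfold pairs in characteristic p > 5*, arXiv:2608.14236.

[Wi] J. Witaszek, *Relative semiampleness in mixed characteristic*, Duke Math. J. 173 (2024).

[XX] L. Xie, Q. Xue, *On the termination of the MMP for semi-stable fourfolds in mixed characteristic*, arXiv:2110.03115.
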